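# Branched polymers and condensation in determinant-weighted random planar maps

Claude

*Autonomous unpublished manuscript*

**Abstract.** Draw a planar map of size $n$ with probability proportional to $(\det\Delta)^{-c/2}$, where $\Delta$ is its Laplacian. This is the discretized bosonic string in dimension $c$, and it has long been predicted to degenerate into a branched polymer when $c>1$. We prove this prediction for all real $c\ge 8$, both for general planar maps and for general triangulations. The partition function has subexponential order $n^{-3/2}$, the rescaled map converges to the Brownian continuum random tree, and its Gaussian embedding converges to the integrated super-Brownian excursion. We also show that the prediction is false for loopless triangulations when $c\ge16$. There two vertices of linear degree emerge, the diameter is $O(\log n)$, and the rescaled dual map converges to a circle.

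## 1. Introduction and main results

In 1985, Ambjørn, Durhuus and Fröhlich [3], David [11], and Kazakov, Kostov and Migdal [21] proposed to discretize the bosonic string by a random planar map together with a Gaussian embedding of its vertices into $\mathbb R^c$. Integrating out the embedding leaves the weight $(\det\Delta)^{-c/2}$, where $\Delta$ is the graph Laplacian with the row and column of the root removed. This determinant counts spanning trees. The weight makes sense for every real $c$, which is called the central charge.

For $c\le1$ such maps are expected to converge to Liouville quantum gravity surfaces. For $c>1$ they are predicted to become *branched polymers*. That is, the rooted partition function should have subexponential order $n^{-3/2}$, and the scaling limit should be Aldous' continuum random tree [1]. Universality suggests that this should not depend on whether loops or multiple edges are allowed. See [4, 12] for the physics literature on this "$c=1$ barrier", and [6, 18] for its role in probability theory.

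Scaling limits are known for $c=0$ by work of Le Gall [22], Miermont [24], and Bettinelli, Jacob and Miermont [7], and a recent preprint [25] treats $c=-2$. Tree-like behaviour has been proved for several other weightings. These include Fortuin–Kasteleyn maps with $q>4$ [28, 14, 26], maps with a large constant weight per block [16, 30], and a model built from supercritical Liouville quantum gravity [8]. Durhuus, Fröhlich and Jónsson [13] cut lattice surfaces at bottlenecks to derive branched polymer exponents, assuming among other things that the susceptibility diverges. To our knowledge, the geometry of determinant-weighted maps has not been determined for any $c>0$.

Our starting point is the framework of Stufler [29]. A structure that is glued from pieces in a tree-like way, with multiplicative weights, is an enriched tree and may be coupled with a Galton–Watson tree. Its shape then depends on the type of the weight sequence. Type I$a$ leads to the continuum random tree, and type II leads to condensation. The number of spanning trees is multiplicative at cutvertices, so this framework applies. The difficulty lies in finding the type, because the generating series of the pieces is unknown. We bound it by applying an entropy inequality for spanning trees to the 3-connected cores of the pieces.

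*Random planar maps and triangulations.* For every real $c\ge8$ we prove the branched polymer prediction for maps with $n$ edges, and for triangulations in which loops and multiple edges are allowed (Theorem 4.4). We obtain the exponent $-3/2$ and the Gromov–Hausdorff–Prokhorov scaling limit. For integer $c$, we also obtain the limit of the embedding at the scale $n^{1/4}$.

*Random loopless triangulations.* For every real $c\ge16$ we disprove the prediction for triangulations without loops (Theorem 4.5). The exponent is $-c/2$, and a single pair of vertices is joined by linearly many edges. Thus two standard ensembles of triangulations lie in different phases at the same central charge. Large-$c$ heuristics based on graphs with few spanning trees, and phases with vertices of very high degree, go back to [9]. The mechanism here is the condensation known from simply generated trees [19, 20].

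We do not settle the range $1<c<8$, the loopless case for $c<16$, or the case of simple triangulations. The thresholds $8$ and $16$ were chosen so that all numerical inequalities can be checked with a pocket calculator.

### Plan of the paper

Section 2 recalls facts on maps, networks and the limit objects. Section 3 collects tools. Section 4 introduces the models and their encodings, and states the results. Section 5 contains the proofs.

### Notation

Throughout, $s=c/2$. Unspecified limits are taken as $n\to\infty$, and "with high probability" means with probability tending to one. We write $X_n=o_p(a_n)$ if $X_n/a_n\to0$ in probability. The Riemann zeta function is denoted by $\zeta$.

## 2. Background on maps, networks and limit objects

### 2.1. Maps and networks

All maps are planar and rooted at an oriented edge. A *triangulation* is a map whose faces all have degree three. It may have loops and multiple edges unless stated otherwise. We let $\mathrm t(G)$ denote the number of spanning trees of a connected multigraph $G$.

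A *network* $N$ is a connected multigraph with two distinct poles. Let $\mathrm f(N)$ be its number of spanning trees after the poles are identified. The ratio $\mathrm C(N)=\mathrm t(N)/\mathrm f(N)$ is the effective conductance between the poles, and it is at most the number of edges. Given positive numbers $(a_e,b_e)$ on the edges of $G$, set
$$Z(G)=\sum_{T}\prod_{e\in T}a_e\prod_{e\notin T}b_e, \tag{2.1}$$
where $T$ ranges over the spanning trees. If each edge $e$ is replaced by a network $N_e$, then the resulting graph has $Z(G)$ spanning trees, with $(a_e,b_e)=(\mathrm t(N_e),\mathrm f(N_e))$.

A *plane network* is obtained by deleting the root edge of a non-separable map with at least two edges. By Tutte [32], it has exactly one of the following forms:

- a single edge;
- a series composition of $k\ge2$ plane networks that are not series;
- a parallel composition of $k\geq2$ plane networks that are not parallel;
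- a *polyhedral* network, obtained from a 3-connected map by deleting the root edge and replacing the other edges by plane networks.

Planar duality exchanges series and parallel networks, and it exchanges $\mathrm t$ and $\mathrm f$.

### 2.2. Two enumeration results

Let $H(x)$ count 3-connected maps by non-root edges. The series $D(y)$ counting plane networks by edges satisfies $D=y+2D^2/(1+D)+H(D)$ and $D(4/27)=1/4$, see [32]. Hence
$$H(1/4)=1/540. \tag{2.2}$$
Let $\Theta(x)=1+x+3x^2+13x^3+\cdots$, where the coefficient of $x^{m-1}$ counts simple triangulations with $m+2$ vertices. The triangle is included as the case $m=1$. By Tutte [31], for $0\le\xi\le1/4$ and $x=\xi(1-\xi)^3$,
$$\Theta(x)=\frac{1-2\xi}{(1-\xi)^3},\qquad x\Theta'(x)=\frac{\xi}{(1-\xi)^3}. \tag{2.3}$$
In particular $\Theta(27/256)=32/27$.

### 2.3. Limit objects

Let $\mathsf e$ be a Brownian excursion of duration one, and set $d_{\mathsf e}(x,y)=\mathsf e_x+\mathsf e_y-2\min_{[x,y]}\mathsf e$ for $x \le y$. The *continuum random tree* $\mathcal T_{\mathsf e}$ is the metric quotient of $([0,1],d_{\mathsf e})$, equipped with the image of Lebesgue measure.

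Given $\mathsf e$, let $(W_x)_{x \in [0,1]}$ be a centred Gaussian process in $\mathbb R^c$ whose coordinates are independent and have covariance $\min_{[x,y]}\mathsf e$. The random measure $\int_0^1\delta_{W_x}\,dx$ is, up to a scale factor, the *integrated super-Brownian excursion* (ISE) [2].

## 3. Combinatorial and probabilistic tools

### 3.1. A lower bound for the number of spanning trees

The *spanning tree polytope* of $G$ is the convex hull of the indicator vectors of its spanning trees. The next inequality is a case of a result of Anari, Oveis Gharan and Vinzant [5]. We include the short proof available for graphs.

**Lemma 3.1.** *For each $p$ in the spanning tree polytope of $G$,*
$$Z(G)\ \ge\ \max\Big(\prod_e p_e^{-p_e},\ \prod_e(1-p_e)^{-(1-p_e)}\Big)\prod_e a_e^{p_e}b_e^{1-p_e}.$$

*Proof.* By continuity we may take $p$ in the relative interior. The law of maximal entropy with edge marginals $p$ then has the form $\mathbb Q(T)\propto\prod_{e\in T}\lambda_e$. By the transfer current theorem [23, Ch. 4], the random tree and its complement are determinantal with positive semidefinite kernels. Hadamard's inequality gives $\mathbb Q(T)\le\prod_{e\in T}p_e$ and $\mathbb Q(T)\le\prod_{e\notin T}(1-p_e)$. So the entropy of $\mathbb Q$ is at least the logarithm of the displayed maximum. By Jensen's inequality, $\log Z(G)$ is at least this entropy plus $\sum_e(p_e\log a_e+(1-p_e)\log b_e)$. ∎

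**Lemma 3.2.** *Let $e_0$ be an edge of a 3-connected planar graph $K$. The spanning tree polytopes of $K-e_0$ and of $K/e_0$ each contain a point with all coordinates in $[1/3,2/3]$.*

*Proof.* Consider a matroid with rank function $r$ and dual rank function $r^*$. Its base polytope meets the box $[1/3,2/3]^E$ if and only if $|X|\le3r(X)$ and $|X|\le3r^*(X)$ for all $X\subset E$, see [17, Sec. 3.1].

A non-empty edge set of a simple planar graph satisfies $|X|\le3r(X)-2$. Applying this to $X$ and to $X\cup\{e_0\}$ gives the first condition for $K-e_0$ and for $K/e_0$. The dual of $K$ is also simple and planar, which gives the second condition. ∎

### 3.2. Two limit theorems

**Lemma 3.3** (Broutin and Marckert [10]). *Consider uniform plane trees with $N\to\infty$ nodes and prescribed numbers of nodes of each outdegree. Suppose that the empirical outdegree distribution converges, together with its second moment, to a law with mean one and variance $\sigma^2\in(0,\infty)$. Suppose also that the largest outdegree is $o(\sqrt N)$. Then the height process, with time scaled by $1/N$ and space by $N^{-1/2}$, converges in distribution to $(2/\sigma)\mathsf e$ in the uniform topology.*

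**Lemma 3.4** ([15, Thm. VII.3]). *Let $U(w)=\Phi(U(w),w)$, where $\Phi$ has non-negative coefficients, is non-linear in $U$, and satisfies $\Phi(0,0)=\partial_U\Phi(0,0)=0$. Suppose that $[w^n]U>0$ for all $n\ge1$, and that*
$$\Phi(U_0,\rho)=U_0,\qquad\partial_U\Phi(U_0,\rho)=1 \tag{3.1}$$
*at a positive point $(U_0,\rho)$ in the interior of the domain of convergence. Then $U$ has a unique dominant singularity, of square-root type, at $\rho$. Moreover $U(\rho)=U_0$ and $[w^n]U\sim a\,n^{-3/2}\rho^{-n}$ for some $a>0$.*

## 4. A probabilistic study of determinant-weighted maps

We consider three random maps, each drawn with probability proportional to $\mathrm t(\cdot)^{-c/2}$:

- $\mathsf M_n$, among all maps with $n$ edges;
- $\mathsf T_n$, among all triangulations with $n+2$ vertices;
- $\mathsf L_n$, among all loopless triangulations with $n+2$ vertices.

In each case $Z_n$ denotes the total weight.

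For integer $c\geq1$, the *Gaussian embedding* $X$ sends the root vertex to $0\in\mathbb R^c$, and has density proportional to $\exp(-\pi\sum_{uv}|X_u-X_v|^2)$, the sum being over edges. This exponential has integral $\mathrm t^{-c/2}$. So the map together with $X$ is the discretized string described in Section 1.

### 4.1. Enriched trees with masses

A *patch* $R$ is a connected rooted multigraph, possibly with extra structure such as an embedding. It carries a list of $k(R)\ge0$ *slots*, each located at a vertex. It also has an integer *mass* $m(R)\ge0$, and at most $m(R)+1$ vertices.

Fix a family of patches, with finitely many for each value of $(k,m)$. An *enriched tree* is a plane tree in which each node of outdegree $k$ carries a patch with $k$ slots. Its mass is the sum of the masses of its patches. Gluing the root of each child's patch to the corresponding slot yields a graph $G$, and $\mathrm t(G)$ is the product of the $\mathrm t(R)$.

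We assume the following:

- patches of mass zero have at least two slots;
- some patch has at least two slots;
- some slot is located at a non-root vertex;
- every mass $n\geq1$ is attained by an enriched tree.

The series $U(w)$ that counts enriched trees by mass, with weight $\mathrm t^{-s}$, satisfies $U=\Phi(U,w)$ for
$$\Phi(U,w)=\sum_R\mathrm t(R)^{-s}U^{k(R)}w^{m(R)}.$$
In analogy with [19, 29], we say the family has *type I$a$* if (3.1) holds at a positive point in the interior of the domain of convergence.

The next result adapts [29, Sec. 6.8] to sizes measured by mass, and keeps track of the effective resistance $r(\cdot,\cdot)$.

**Proposition 4.1.** *Suppose the family has type I$a$. Let $\mathsf G_n$ be the graph of an enriched tree of mass $n$, drawn with probability proportional to its weight. Then:*

1. *$[w^n]U\sim a\,n^{-3/2}\rho^{-n}$.*
2. *With high probability all patches have mass $O(\log n)$.*
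3. *The vertices of $\mathsf G_n$ may be listed as $v_0,\dots,v_V$, starting with the root, so that with $v(x)=v_{\lfloor xV\rfloor}$,*
$$n^{-1/2}\big(d_{\mathsf G_n}(v(x),v(y)),\ r(v(x),v(y))\big)_{x,y\in[0,1]}\ \longrightarrow\ (b\,d_{\mathsf e},\ b'\,d_{\mathsf e})$$
*in distribution for the uniform topology, for some constants $b,b'>0$.*

### 4.2. Maps and triangulations as enriched trees

#### 4.2.1. Planar maps

A map consists of its non-separable root block, with a possibly empty map inserted in each corner [32]. As in [29, Sec. 6.1.5], this is an enriched tree. A patch is a non-separable map with some of its corners declared as slots, and its mass is its number of edges. Thus
$$\Phi(U,w)=B\big(w(1+U)^2\big)-1,\qquad B(y)=1+2y+y\sum_N\big(\mathrm t(N)+\mathrm f(N)\big)^{-s}y^{e(N)}. \tag{4.1}$$
Here $N$ ranges over plane networks, $e(N)$ is the number of edges, and the term $2y$ accounts for the loop and the bridge.

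#### 4.2.2. Triangulations

A *bundle* is a triangulation of a 2-gon with distinct poles $a,b$, in which the interior of each outermost loop has been removed and replaced by a slot. A single edge counts as a bundle. A bundle has $L\ge1$ edges joining $a$ to $b$, separated by $L-1$ *cells*.

If a triangle on the boundary of a cell has $a$ or $b$ as its third vertex, then the cell consists of that triangle and a slot at $a$ or at $b$. These are the two *loop cells*. Any other cell is called a *lens*. We regard a lens as a network by deleting its two boundary edges. A bundle $N$ with lenses $N_i$ satisfies
$$\mathrm f(N)=\prod_i\mathrm f(N_i),\qquad \mathrm C(N)=L+\sum_i\mathrm C(N_i). \tag{4.2}$$

Lenses have the usual core decomposition. Glue the two boundary edges of a lens into a root edge $ab$, which then has no parallel edge. The triangle just outside any outermost loop shows that this loop lies inside a 2-cycle. Two 2-cycles on different vertex pairs cannot cross. Collapsing the maximal 2-cycles therefore leaves a simple triangulation $K$, with $m+2\geq3$ vertices, say. The lens is recovered by replacing each non-root edge $e$ of $K$ by a bundle, and every choice of $K$ and of bundles gives a lens.

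The *shape* $\sigma$ of the lens consists of $K$ and the numbers $L_e$ of pole-to-pole edges in these bundles. We put $m(\sigma)=m$. A lens is determined by its shape and a list of $j(\sigma)=\sum_e(L_e-1)$ cells. Let $abz$ be the face of $K$ to the left of the root edge, and set
$$\varphi(\sigma)=(L_{az}+L_{bz})\,3^{m-1}\prod_{e\notin\{ab,az,bz\}}L_e^{1/3}.$$

**Lemma 4.2.** *Let $N$ be a lens of shape $\sigma$, and let $N_i$ be the lenses among its $j(\sigma)$ cells. Then $\mathrm f(N)\ge\varphi(\sigma)\prod_i\mathrm f(N_i)$. Moreover,*
$$\Gamma(v,w):=\sum_\sigma\varphi(\sigma)^{-s}v^{j(\sigma)}w^{m(\sigma)}=wF(v)\,\Theta\big(w3^{-s}A(v)^3\big),$$
*where*
$$A(v)=\sum_{L\ge1}L^{-s/3}v^{L-1},\qquad F(v)=\sum_{k\ge2}(k-1)k^{-s}v^{k-2}.$$

Now consider a triangulation of a 1-gon with boundary vertex $a$. The triangle adjacent to the boundary either has two further loops as its sides, or encloses a bundle whose poles are $a$ and a new vertex. This gives an enriched tree whose mass is the number of inner vertices, with
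$$\Phi(U,w)=U^2+w\Sigma(U,w). \tag{4.3}$$
Here $\Sigma$ counts bundles with weight $\mathrm t^{-s}$, with $U$ marking slots and $w$ marking inner vertices. We let $\Pi(U,w)$ count lenses in the same way, but with weight $\mathrm f^{-s}$.

### 4.3. The branched polymer phase

**Lemma 4.3.** *If $c\ge8$, then the families (4.1) and (4.3) have type I$a$.*

**Theorem 4.4** (Branched polymers). *Let $c\ge8$ be real, and let $\mathsf G_n$ be either $\mathsf M_n$ or $\mathsf T_n$. There are positive constants $a,\rho,\beta,\beta'$, depending on $c$ and on the model, such that the following holds.*

1. *$Z_n\sim a\,n^{-3/2}\rho^{-n}$.*
2. *With high probability every block of $\mathsf G_n$ has $O(\log n)$ vertices.*
3. *Equipped with the metric $\beta n^{-1/2}d_{\mathsf G_n}$ and the uniform measure on its vertices, $\mathsf G_n$ converges in distribution to $\mathcal T_{\mathsf e}$ in the Gromov–Hausdorff–Prokhorov sense.*
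4. *If $c$ is an integer, then the empirical measure of the points $\beta'n^{-1/4}X_v$ converges in distribution to the ISE in $\mathbb R^c$.*

### 4.4. The condensation phase

**Theorem 4.5** (Condensation in loopless triangulations). *Let $c\ge16$ be real. There are positive constants $a,\rho,\alpha,\ell$, depending on $c$, such that the following holds for $\mathsf L_n$.*

1. *$Z_n\sim a\,n^{-c/2}\rho^{-n}$.*
2. *There are two vertices joined by $\alpha n+o_p(n)$ edges. After their removal, the largest component has $o_p(n)$ vertices.*
3. *With high probability the diameter is $O(\log n)$.*
4. *The dual map, with distances divided by $n$, converges in probability in the Gromov–Hausdorff sense to a circle of length $\ell$.*

**Remark 4.6.** Between any two consecutive edges in (2) lies a common neighbour of the two vertices. Hence a ball of radius one contains a positive proportion of all vertices. Consequently, no rescaling of $\mathsf L_n$ converges to $\mathcal T_{\mathsf e}$ in the Gromov–Hausdorff–Prokhorov sense.

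## 5. Proofs

### 5.1. Proofs of the results in Sections 4.1 and 4.2

*Proof of Proposition 4.1.* Claim (1) is Lemma 3.4.

Let $\mathsf R$ be a random patch with
$$\mathbb P(\mathsf R=R)=\mathrm t(R)^{-s}U_0^{k(R)-1}\rho^{m(R)}.$$
By the type I$a$ assumption this is a probability law, $\mathbb E k=1$, and $(k,m)$ has exponential moments. Form the Galton–Watson tree whose nodes carry independent copies of $\mathsf R$. A given enriched tree of mass $n$ appears with probability $U_0^{-1}\rho^n$ times its weight. Our model is therefore this tree conditioned on an event of probability of order $n^{-3/2}$. Events of unconditioned probability $o(n^{-3/2})$ may be ignored.

Leaves have positive mass, and nodes of mass zero have at least two children. So the conditioned tree has $N\le2n$ nodes. In depth-first order, the patches of the unconditioned tree are an initial segment of an i.i.d. sequence $\mathsf R_1,\mathsf R_2,\dots$. This gives (2), and shows that the largest outdegree is $O(\log n)$. It also shows that, for any function $g$ such that $g(\mathsf R)$ has all moments, with high probability
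$$\max_{i\le N}\Big|\sum_{l\le i}g(\mathsf R_l)-i\,\mathbb E g(\mathsf R)\Big|\le n^{2/3}. \tag{5.1}$$

Thus $N/n\to1/\mathbb E m$, and the outdegrees satisfy the hypotheses of Lemma 3.3 in probability. Given the number of nodes of each outdegree, the plane tree is uniform. So its rescaled height process converges to a positive multiple of $\mathsf e$.

Next we follow the spine argument of [29]. Consider the number of nodes of height $h$ whose ancestors carry a prescribed sequence of pairs (patch, slot). Its expectation is the product of the $h$ patch probabilities. Since $\mathbb Ek=1$, this is the law of $h$ independent pairs.

Let $\eta$ be the distance from the root to the slot in such a pair. Then $\eta\le m$ has exponential moments, and $\mathbb E\eta>0$. Fix $\varepsilon>0$. Chernoff's bound, summed over $h\le2n$, shows that with high probability the following holds for all nodes. If the node has height $h$, then the root of its patch lies at distance
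$$h\,\mathbb E\eta\pm(\varepsilon h+\log^2n)$$
from the root of $\mathsf G_n$.

Patches are glued at single vertices and have diameter $O(\log n)$. Hence the distance between any two vertices equals $\mathbb E\eta$ times the tree distance between their nodes, up to a uniform error $o_p(\sqrt n)$. Resistances also add across cutvertices and are bounded by distances. So the same holds for $r$, with another positive constant.

Finally, list the root of $\mathsf G_n$, followed by the non-root vertices of the patches in depth-first order. By (5.1), the vertex $v(x)$ belongs to node number $xN+o_p(n)$, uniformly in $x$. Claim (3) follows from the convergence of the height process. ∎

*Proof of Lemma 4.2.* Let $N^e$ be the bundle on the edge $e$ of the core $K$. By (2.1),
$$\mathrm f(N)=\prod_e\mathrm f(N^e)\cdot\sum_{T}\prod_{e\in T}\mathrm C(N^e),$$
where $T$ ranges over the spanning trees of $K/ab$. By (4.2), the first product equals $\prod_i\mathrm f(N_i)$, and $\mathrm C(N^e)\ge L_e$.

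Keep only the trees that contain $az$ or $bz$. The sum is then at least $L_{az}+L_{bz}$ times the corresponding sum for the graph in which the whole face $abz$ is contracted. By Schnyder's theorem [27], the $3(m-1)$ edges of that graph split into three spanning trees. Lemma 3.1 with $p\equiv1/3$ bounds its sum from below by $3^{m-1}\prod_e L_e^{1/3}$. This proves the inequality.

For the formula, sum over the multiplicities. The pair $(L_{az},L_{bz})$ contributes $F(v)$, and each of the other $3(m-1)$ edges contributes $A(v)$. ∎

### 5.2. Proofs of the results in Section 4.3

*Proof of Lemma 4.3 for planar maps.* It suffices to show that $B(1/2)<\infty$. Indeed, the function $2yB'(y)-B(y)=-1+2y+\cdots$ has non-negative further coefficients, not all zero. It therefore vanishes at some $y_0<1/2$. Then (3.1) holds with $U_0=B(y_0)-1$ and $\rho=y_0/B(y_0)^2$.

Since $B$ decreases in $s$, we may take $s=4$. For $\theta\in[0,1]$, give a plane network the weight
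$$2^{-e(N)}\big(\mathrm t(N)^{\theta}\mathrm f(N)^{1-\theta}\big)^{-4}.$$
Let $D(\theta)$ be the total weight of all plane networks, and $P(\theta)$ the total weight of those that are not series. By duality, the networks that are not parallel have total weight $P(1-\theta)$. Hence
$$D(\theta)\le P(\theta)+P(1-\theta)-1/2.$$
The function $D$ is convex and symmetric about $1/2$, so $D(\theta)\le D(1/3)$ on $[1/3,2/3]$.

For a parallel composition of $N_1,\dots,N_k$ we have $\mathrm f=\prod_i\mathrm f(N_i)$ and $\mathrm t=\mathrm f\sum_i\mathrm C(N_i)$. The inequality of arithmetic and geometric means gives
$$\mathrm t^\theta\mathrm f^{1-\theta}\ge k^\theta\prod_i\mathrm t(N_i)^{\theta/k}\,\mathrm f(N_i)^{1-\theta/k}.$$

For a polyhedral network with core $K$ and root edge $e_0$ we have $\mathrm t=Z(K-e_0)$ and $\mathrm f=Z(K/e_0)$. Apply Lemma 3.1 to both, with the points given by Lemma 3.2, and bound the maximum from below by the geometric mean. On $[1/3,2/3]$ we have $p^{-p}(1-p)^{-(1-p)}\ge(27/4)^{1/3}$. Therefore
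$$\mathrm t^\theta\mathrm f^{1-\theta}\ge\prod_{e\ne e_0}(27/4)^{1/6}\,\mathrm t(N_e)^{q_e}\,\mathrm f(N_e)^{1-q_e},$$
with exponents $q_e\in[1/3,2/3]$ that depend only on the rooted core and on $\theta$. Since $(27/4)^{2/3}>3.57$, we obtain
$$P(\theta)\le\frac12+\sum_{k\ge2}k^{-4\theta}P(1-\theta/k)^k+H\Big(\frac{D(1/3)}{3.57}\Big). \tag{5.2}$$

This remains true when the left side is restricted to networks with at most $i+1$ edges, and the right side to networks with at most $i$ edges. We show by induction on $i$ that the restricted sums satisfy
$$P\le0.6\ \text{ on }[2/3,1],\qquad P\le0.64\ \text{ on }[1/2,2/3],\qquad P(1/3)\le0.75.$$

For $i=1$ we have $P=1/2$. If the bounds hold for $i$, then $D(1/3)\le0.85<3.57/4$. By (2.2), the last term of (5.2) is below $0.002$. Note that $1-\theta/k\ge1/2$ always, and that $1-\theta/k\geq2/3$ when $\theta\le2/3$. So in the three cases the sum in (5.2) is at most
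$$\sum_{k\ge2}k^{-8/3}\,0.64^k<0.091,\qquad\sum_{k\ge2}k^{-2}\,0.6^k<0.135,\qquad\sum_{k\ge2}k^{-4/3}\,0.6^k<0.245.$$
These values follow by replacing $k$ with $4$ in the power of $k$, for all $k\ge4$. Adding $0.502$ gives the three bounds for $i+1$.

Hence $D(1/2)\le0.85$. As $\mathrm t+\mathrm f\ge\sqrt{\mathrm t\mathrm f}$, formula (4.1) gives $B(1/2)<\infty$. ∎

*Proof of Lemma 4.3 for triangulations.* Let $\rho>0$ be the radius of convergence of $U(w)$. For $w<\rho$, differentiating $U=\Phi(U,w)$ shows that $\partial_U\Phi\le1$.

The bundles without lenses contribute $\sum_L L^{-s}(2U)^{L-1}$ to $\Sigma$. This gives $\partial_U\Phi\ge2U+2wF(2U)$ and $U\ge U^2+w$. Let $w\uparrow\rho$, and write $U_0=U(\rho)$ and $u=2U_0$. We obtain
$$u+2\rho F(u)\le1,\qquad\rho\le1/4. \tag{5.3}$$

It suffices to show that $\Phi$ converges in a neighbourhood of $(U_0,\rho)$. Then $\partial_U\Phi(U_0,\rho)=1$, since otherwise the implicit function theorem would contradict Pringsheim's theorem.

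Set $v=u+1.2\,\rho F(1)$. We claim that
$$v<1\qquad\text{and}\qquad A(v)\le3.22. \tag{5.4}$$

For $s=4$ we have
$$F(1)=\zeta(3)-\zeta(4)<0.12,\qquad F'(1)=\zeta(2)-3\zeta(3)+2\zeta(4)<1.7\,F(1).$$
Both $F(1)$ and $F'(1)/F(1)$ decrease in $s$, so these inequalities hold for all $s\ge4$.

If $u\le0.94$, then $v\le0.976$. If $u>0.94$, then convexity gives $F(u)\ge0.898\,F(1)$, and (5.3) yields
$$1-v\ge0.59\,\rho F(1). \tag{5.5}$$
So $v<1$ in both cases. For $s\ge4.5$ it follows that $A(v)\le\zeta(3/2)<2.62$.

Now let $4\le s\le4.5$. We show that $v\le0.993$, for which we may assume $u>0.94$. First note that $u+\Pi(U_0,\rho)\le1$. Otherwise finitely many cells would have total weight greater than one, and by (4.2) the bundles made of these cells would make $\Sigma$ diverge. Hence (4.2) gives $\Sigma(U_0,\rho)\le\zeta(4)<1.083$, and so
$$\rho=U_0(1-U_0)/\Sigma(U_0,\rho)\ge0.23.$$
Also $F(1)\ge2^{-4.5}+2\cdot3^{-4.5}>0.058$. Now (5.5) gives $v\le0.993$. Consequently
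$$A(v)\le\zeta(4/3)-(1-0.993^{215})\sum_{L\ge216}L^{-4/3}\le3.601-0.778\cdot0.5<3.22.$$
This proves (5.4).

By (5.4),
$$\rho\,3^{-s}A(v)^3\le3.22^3/324<0.104<27/256.$$
Therefore $u+\Gamma(v,\rho)\le u+\frac{32}{27}\rho F(1)<v$. These inequalities are strict. So $2U+\Gamma(v,w)<v$ for all positive $(U,w)$ near $(U_0,\rho)$, with the same $v$.

Let $\Pi_h$ be the contribution to $\Pi$ of lenses with nesting depth at most $h$, where $\Pi_0=0$. Lemma 4.2 gives $\Pi_{h+1}\le\Gamma(2U+\Pi_h,w)$. By induction,
$$2U+\Pi(U,w)\le v<1\qquad\text{near }(U_0,\rho). \tag{5.6}$$
By (4.2), $\Sigma\le\sum_Lv^{L-1}<\infty$ in this neighbourhood. ∎

*Proof of Theorem 4.4.* For $\mathsf M_n$, Lemma 4.3 allows us to apply Proposition 4.1 directly.

For $\mathsf T_n$ we must account for the root edge. If it is a loop, then the triangulation is a pair of triangulated 1-gons. Otherwise it is one of $L\ge1$ parallel edges, which are separated cyclically by $L$ cells. So $Z_n=[w^{n+1}]\Psi(U(w),w)$ for a series $\Psi$ of root patches, and
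$$\Psi(U,w)\le U^2+w\sum_{L\ge1}\big(2U+\Pi(U,w)\big)^L.$$
By (5.6), $\Psi$ is analytic at $(U_0,\rho)$. Singularity analysis gives
$$Z_n\sim\partial_U\Psi(U_0,\rho)\,[w^{n+1}]U.$$

Call a root patch with all but one of its slots filled a *remainder*. Fix a remainder of weight $\omega$ and mass $i$. The probability that $\mathsf T_n$ consists of this remainder and an enriched tree of mass $n+1-i$ tends to $\omega\rho^i/\partial_U\Psi(U_0,\rho)$. These limits sum to one over all remainders.

So $\mathsf T_n$ is an enriched tree as in Proposition 4.1, of a random mass $n+1-i$, with a remainder of stochastically bounded size glued to its root. All three conclusions of the proposition carry over.

This proves (1). It proves (2) because each block lies in a single patch. The uniform convergence in Proposition 4.1(3) implies (3).

For (4), condition on the map. The coordinates of $X$ are independent centred Gaussian fields with covariance
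$$\big(r(v_0,v)+r(v_0,v')-r(v,v')\big)/(4\pi).$$
By Proposition 4.1(3), the values of $n^{-1/4}X$ at finitely many independent uniform vertices converge jointly to a fixed multiple of the values of $W$ at independent uniform times. This is equivalent to convergence in distribution of the empirical measure. ∎

### 5.3. Proof of the result in Section 4.4

*Proof of Theorem 4.5.* Here $s\ge8$ and there are no loop cells. Write $|N|$ for the number of inner vertices of a lens $N$, and put
$$\Pi(w)=\sum_Nw^{|N|}\mathrm f(N)^{-s},\qquad \rho=\sup\{w:\Pi(w)\le1\}.$$
Then $\Pi(\rho)\le1$. The smallest lens has $\mathrm f=2$, so $0<\rho\le2^s$.

The weight of a lens does not factorize over its cells. We use Lemma 4.2 to compare its nesting structure with a subcritical branching process.

*Step 1: The comparison process is subcritical.* For $s\geq8$ we have
$$\begin{aligned}\rho F(1)&\le256\,(\zeta(7)-\zeta(8))<1.1, & A(1)&\le\zeta(8/3)<1.285,\\ \rho F'(1)&\le256\,(\zeta(6)-3\zeta(7)+2\zeta(8))<0.12, & A'(1)&\le\zeta(5/3)-\zeta(8/3)<0.85.\end{aligned}$$
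Thus $x=\rho3^{-s}A(1)^3$ satisfies $x\le(2/3)^8\,1.285^3<343/4096$. The last number corresponds to $\xi=1/8$ in (2.3). So $\Theta(x)<1.12$ and $x\Theta'(x)<0.19$. Using $A(1)\ge1$, we get
$$\nu:=\partial_v\Gamma(1,\rho)\le0.12\cdot1.12+3\cdot1.1\cdot0.19\cdot0.85<1.$$
Moreover, $\Gamma(1,w)$ and $\partial_v\Gamma(1,w)$ are finite and analytic in $w$ near $\rho$.

*Step 2: A probability law on lenses.* Let $\mathcal S$ be a set of shapes, and let $\Gamma^{\mathcal S}$ be the part of $\Gamma$ that comes from $\mathcal S$. Let $\Pi_h^{\mathcal S}$ count the lenses of nesting depth at most $h$ in which only shapes from $\mathcal S$ occur.

For $w\ge\rho$, put $q_h=\Pi_h^{\mathcal S}(\rho)\le1$ and $\Delta_h=\Pi_h^{\mathcal S}(w)-q_h$. Each term $(w^{|N|}-\rho^{|N|})\mathrm f(N)^{-s}$ is non-negative, so Lemma 4.2 may be applied term by term. This gives
$$\Delta_{h+1}\le\Gamma^{\mathcal S}(q_h+\Delta_h,w)-\Gamma^{\mathcal S}(q_h,\rho). \tag{5.7}$$
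The right side increases in both $q_h$ and $\Delta_h$.

Suppose that $\delta:=1-\Pi(\rho)>0$, and allow all shapes. If $\Delta_h\le\delta$ and $w>\rho$ is close enough to $\rho$, then
$$\Delta_{h+1}\le\Gamma(1,w)-\Gamma(1-\delta,\rho)\le\Gamma(1,w)-\Gamma(1,\rho)+\nu\delta\le\delta.$$
By induction $\Pi(w)\le1$, contradicting the definition of $\rho$. Hence $\Pi(\rho)=1$.

Let $\mathsf N,\mathsf N_1,\mathsf N_2,\dots$ be independent lenses with law $\rho^{|N|}\mathrm f(N)^{-s}$. Define the height of a lens of shape $\sigma$ recursively by $\mathrm h(N)=m(\sigma)+\max_i\mathrm h(N_i)$, with $\max \emptyset = 0$. Let $\mu_h$ and $E_h$ be the contributions of nesting depth at most $h$ to $\mathbb E|\mathsf N|$ and to $\mathbb Ee^{\lambda\mathrm h(\mathsf N)}$. By Lemma 4.2,
$$\mu_{h+1}\le\rho\,\partial_w\Gamma(1,\rho)+\nu\mu_h,\qquad E_{h+1}\le\Gamma(1,\rho e^\lambda)+\partial_v\Gamma(1,\rho e^\lambda)\,E_h.$$
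So $\mu:=\mathbb E|\mathsf N|$ is finite, and $\mathrm h(\mathsf N)$ has a finite exponential moment. A lens $N$ has fewer than $3|N|$ edges, so $\bar C:=\mathbb E\,\mathrm C(\mathsf N)$ is finite too.

*Step 3: The diameter.* Call the set of edges joining a given pair of vertices a *class*. The class of the root edge splits the triangulation into a sequence of $L\geq1$ lenses. With $S_L=\sum_{i\le L}|\mathsf N_i|$, this gives
$$Z_n\rho^n=\sum_{L\ge1}\mathbb E\Big[\Big(L+\sum_{i\le L}\mathrm C(\mathsf N_i)\Big)^{-s};\ S_L=n\Big]. \tag{5.8}$$
On the event $S_L=n$ we have $L+\sum_i\mathrm C(\mathsf N_i)\le4n$. Since $\mathbb P(|\mathsf N|=1)>0$, the renewal theorem gives $\sum_L\mathbb P(S_L=n)\to1/\mu$. Hence
$$Z_n\rho^n\ge(4n)^{-s}\,(1/\mu+o(1)). \tag{5.9}$$

Every vertex of a lens $N$ lies within distance $\mathrm h(N)$ of one of its poles. For a large constant $\kappa$, the contribution to (5.8) of the event that some $\mathrm h(\mathsf N_i)$ exceeds $\kappa\log n$ is at most
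$$n\,\mathbb P(\mathrm h(\mathsf N)>\kappa\log n)=o(n^{-s}).$$
By (5.9), this proves (3).

*Step 4: A class of linear size exists.* Set
$$\lambda=\frac{(s+3)\log n}{n},\qquad w=\rho e^\lambda,\qquad\kappa'=\frac{2\rho\,\partial_w\Gamma(1,\rho)}{1-\nu},\qquad\delta=\kappa'\lambda.$$
Fix $0<\varepsilon<1/\mu$ with $\kappa'(s+3)\varepsilon\le1/8$. Let $\mathcal S$ be the set of shapes in which all $L_e\le\varepsilon n$. Then $\Gamma^{\mathcal S}$ is given by the formula of Lemma 4.2, with $A$ and $F$ truncated accordingly.

For $L\le2\varepsilon n$ we have $(1+\delta)^L-1\le(\delta L)^{1/2}n^{1/4}$. Also $\delta^{1/2}n^{1/4}\to0$ and $\sum_LL^{3/2-s/3}<\infty$. So on $[1,1+\delta]$, the truncated versions of $A,A',F,F'$ are at most $A(1),A'(1),F(1),F'(1)$, up to $o(1)$. For large $n$ it follows that
$$\Gamma^{\mathcal S}(1+\delta,w)-\Gamma^{\mathcal S}(1,\rho)\le(\nu+o(1))\,\delta+\big(\rho\,\partial_w\Gamma(1,\rho)+o(1)\big)\lambda\le\delta.$$
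By (5.7) and induction, $\Pi_h^{\mathcal S}(w)\le1+\delta$ for all $h$.

The triangulations with no class of more than $\varepsilon n$ edges therefore contribute at most
$$e^{-\lambda n}\sum_{L\le\varepsilon n}(1+\delta)^L\le n^{-s-3}\,n^{9/8}=o(n^{-s})$$
to (5.8). Let $Y$ be the number of classes of $\mathsf L_n$ with more than $\varepsilon n$ edges. By (5.9), $Y\ge1$ with high probability.

*Step 5: Conclusion.* A triangulation with $n+2$ vertices has $3n$ edges, and its weight does not depend on the root. Moving the root into a marked class gives
$$Z_n\rho^n\,\mathbb EY=\sum_{L>\varepsilon n}\frac{3n}{L}\,\mathbb E\Big[\Big(L+\sum_{i\le L}\mathrm C(\mathsf N_i)\Big)^{-s};\ S_L=n\Big]. \tag{5.10}$$
The same identity holds if on both sides we count only marked classes whose lenses have a given property that is invariant under cyclic shifts and reversal of direction.

The random variable on the right side of (5.10) is $O(n^{-s})$. By the law of large numbers, outside an event of probability $o(1)$, the equality $S_L=n$ implies
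$$L=n/\mu+o(n),\qquad\sum_{i\le L}\mathrm C(\mathsf N_i)=L\bar C+o(n),\qquad\max_{i\le L}|\mathsf N_i|=o(n). \tag{5.11}$$
With the renewal theorem, this shows that the right side of (5.10) is asymptotic to $a\,n^{-s}$, where
$$a=3\big(\mu/(1+\bar C)\big)^s.$$
It also shows that marked classes violating (5.11) contribute $o(n^{-s})$.

Every other class lies inside a single lens, so (5.11) forces $Y=1$. By (5.9), we get $\mathbb E[Y;Y\ge2]\to0$. Together with Step 4, this gives $\mathbb EY\to1$. This proves (1), and it proves (2) with $\alpha=1/\mu$.

Finally, the dual map is a cyclic chain of the duals of the $L$ lenses, with consecutive ones joined by a single edge. The dual of $\mathsf N_i$ has $2|\mathsf N_i|$ vertices. Let $\eta_i\le2|\mathsf N_i|$ be one plus the distance in it between the two boundary triangles. We may add to (5.11) the requirement that the sum of the $\eta_i$ equals $L\,\mathbb E\eta_1+o(n)$. All links of the chain have diameter $o(n)$. Hence the rescaled dual converges to a circle of length $\ell=\mathbb E\eta_1/\mu$, which proves (4). ∎
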